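\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{corr}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem*{rmks}{Remarks}
\numberwithin{equation}{section}

\title{Melin's inequality for arbitrary systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition for Melin's inequality for systems of pseudodifferential operators, with no hypothesis on the characteristic set or on the multiplicities of the eigenvalues of the principal symbol. We show that the inequality improves by a power when the principal symbol is analytic, and that, unlike in the scalar case, its validity is algorithmically undecidable. As an application, every gap edge of a Harper-like operator with exponentially decaying hopping has one-sided derivatives at every rational flux.
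\end{abstract}
\maketitle

\section{Introduction}

A non-negative function on phase space need not quantize to a non-negative operator. The size of the defect matters in energy estimates for hyperbolic equations, in subelliptic estimates, and in the computation of zero-point energies. The sharp G\aa rding inequality, due to H\"ormander \cite{H66} for scalar operators and to Lax and Nirenberg \cite{LN} for systems, places the defect one order below the operator. For scalar operators Melin \cite{Me} found the best constant in this inequality in 1971. In this article we find it for arbitrary systems.

Let $P$ be a formally self-adjoint, properly supported, classical $N\times N$ pseudodifferential operator of order $m$ on an open set $\Omega\subset\RR^n$. Its Weyl symbol begins with $p_m+p_{m-1}$, where the principal symbol $p_m$ and the subprincipal symbol $p_{m-1}$ are Hermitian. Write $\|\cdot\|_s$ for the Sobolev norms. We say that $P$ satisfies \emph{Melin's inequality} if for every compact $\Omega_0\subset\Omega$ and every $\eps>0$ there is a $C$ such that
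\begin{equation}\label{eq:melin}
(Pu,u)\ge-\eps\|u\|_{(m-1)/2}^2-C\|u\|_{(m-2)/2}^2,\qquad u\in C_0^\infty(\Omega_0;\CC^N).
\end{equation}
It satisfies the \emph{strict} inequality if for every $\Omega_0$ there are $c,C>0$ such that
\begin{equation}\label{eq:strict}
(Pu,u)\ge c\|u\|_{(m-1)/2}^2-C\|u\|_{(m-2)/2}^2,\qquad u\in C_0^\infty(\Omega_0;\CC^N).
\end{equation}
The scalar result reads as follows, see also \cite[Section 22.3]{H85}.

\begin{thm}[Melin]\label{thm:scalar}
Let $N=1$. Then \eqref{eq:melin} holds if and only if $p_m\ge0$ and $p_{m-1}(\rho)+\Tr^+Q_\rho\ge0$ at every zero $\rho$ of $p_m$. Here $Q_\rho(Y)=\frac12p_m''(\rho)(Y,Y)$, and $\Tr^+Q_\rho$ is the sum of its symplectic eigenvalues, which is the bottom of the spectrum of the Weyl quantization $Q_\rho^w$.
\end{thm}

Two things go wrong for systems. A non-negative scalar polynomial of degree two is a translate of its quadratic part plus a non-negative constant, so points near $\rho$ contribute nothing worse than $Q_\rho$. This is false for matrices. Moreover, the eigenvalues of $p_m$ may tend to zero at different rates while the eigenvectors have no limit, so that no fixed block decomposition separates the relevant eigenvalues from the others.

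H\"ormander \cite{H66,H79} reduced estimates of this kind to uniform estimates for Taylor polynomials of the symbol, whose coefficients are unbounded functions of a large parameter. Extensions of Theorem \ref{thm:scalar} under structural hypotheses on the double characteristics were obtained by Brummelhuis \cite{Br} and by Parenti and Parmeggiani \cite{PP}. The result closest to ours is the necessary and sufficient condition of Brummelhuis and Nourrigat \cite{BN}, which applies to a restricted class of systems. See \cite{Br2,Pa} for surveys. To our knowledge, no condition free of the large parameter was known for general systems.

Our condition is stated in terms of the following objects.

\begin{defi}\label{def:tangent}
Let $A\ge0$ be a smooth Hermitian matrix-valued function near $\rho\in\RR^{2n}$. A \emph{tangent symbol} of $A$ at $\rho$ is a locally uniform limit
\begin{equation}\label{eq:tangent}
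q(Y)=\lim_{j\to\infty}h_j^{-1}S_j\,A(X_j+h_j^{1/2}Y)\,S_j,\qquad S_j=\big(1+A(X_j)/h_j\big)^{-1/2},
\end{equation}
where $X_j\to\rho$ and $h_j\to0^+$. We write $\mathcal L_\rho$ for the set of tangent symbols, and $S_q=(1-q(0))^{1/2}=\lim S_j$. Given a second Hermitian symbol $B$, the \emph{Melin value} of $(A,B)$ at $\rho$ is
\[
\mu(\rho)=\sup\big\{\lambda\in\RR:\ q^w+S_q(B(\rho)-\lambda)S_q\ge0\text{ on }\mathscr S(\RR^n;\CC^N)\text{ for all }q\in\mathcal L_\rho\big\}.
\]
\end{defi}

We shall see that every sequence $(X_j,h_j)$ has a subsequence for which the limit exists, and that the tangent symbols form a bounded family of non-negative matrix polynomials of degree at most two. If $A(\rho)>0$ then $\mathcal L_\rho=\{1\}$ and $\mu(\rho)=+\infty$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $P$ be as above, with $N$ arbitrary. When $p_m\ge0$, let $\mu$ denote the Melin value of $(p_m,p_{m-1})$.
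\begin{enumerate}
\item[(i)] Melin's inequality \eqref{eq:melin} holds if and only if $p_m\ge0$ and $\mu\ge0$, that is,
\[
q^w+S_q\,p_{m-1}(\rho)\,S_q\ge0\qquad\text{for all }\rho\in T^*\Omega\setminus0\text{ and }q\in\mathcal L_\rho.
\]
\item[(ii)] The strict inequality \eqref{eq:strict} holds if and only if $p_m\ge0$ and $\mu(\rho)>0$ for every $\rho$.
\item[(iii)] If $p_m$ is real analytic and \eqref{eq:melin} holds, then for every compact $\Omega_0\subset\Omega$ there are $\delta,C>0$ such that
\begin{equation}\label{eq:gain}
(Pu,u)\ge-C\|u\|^2_{(m-1-\delta)/2},\qquad u\in C_0^\infty(\Omega_0;\CC^N).
\end{equation}
\end{enumerate}
\end{thm}

\begin{rmks}
1. Let $N=1$ and $p_m(\rho)=0$. If $S_q=0$ then $q=1$. Otherwise $S_q^{-2}q=Q_\rho(\cdot-Y_0)+c$ with $c\ge0$, and the sequence $X_j=\rho$ gives $q=Q_\rho$. Thus (i) reduces to Theorem \ref{thm:scalar}.

2. For systems the sequence $X_j=\rho$ is not enough. In Appendix \ref{sec:examples} we give two $2\times2$ systems whose symbols agree to infinite order on their common characteristic manifold. One is non-negative and the other violates \eqref{eq:melin}.

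3. For $P=L^*L$, part (ii) characterizes the subelliptic estimate $\|u\|_{1/2}\le C(\|Lu\|+\|u\|)$ for an arbitrary first order system $L$, possibly overdetermined.
\end{rmks}

Testing an estimate on limits of rescaled operators is an idea from the work of Helffer and Nourrigat \cite{HN}, compare also \cite{Br,BN}. The new ingredient here is the matrix normalization by $S_j$ in \eqref{eq:tangent}. It makes the family of local models compact whatever the eigenvalues of $A$ do (Lemma \ref{lem:normal}), and no information about lower bounds is lost when $S_j$ becomes singular (Lemma \ref{lem:stable}). We pass from the local models to the operator with an IMS localization formula, as in Simon's harmonic approximation \cite{Si}. A phase space IMS formula and a scalar mass term, both of which we need, were used by Becker and Wittsten \cite{BW} for $2\times2$ wells with scalar Hessian.

\subsection{The semiclassical ground state energy}
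The Melin value also gives the bottom of the spectrum of a semiclassical system. Let $A,B$ be Hermitian symbols on $\RR^{2n}$, bounded with all derivatives, and put
\begin{equation}\label{eq:E}
E(h)=\inf\Spec\,(A+hB)^w(x,hD).
\end{equation}

\begin{thm}\label{thm:semi}
Assume that $A\ge0$ and that $\det A$ vanishes somewhere. Assume also that either $A\ge c>0$ outside a compact set, or $A$ and $B$ are periodic with respect to a lattice in $\RR^{2n}$. Then $\mu_*=\inf_\rho\mu(\rho)$ is finite and
\[
\liminf_{h\to0^+}E(h)/h=\mu_*.
\]
If $A$ is real analytic, then $E(h)=\mu_*h+\mathcal O(h^{1+\delta})$ for some $\delta>0$.
\end{thm}

\subsection{Undecidability}
The condition in Theorem \ref{thm:scalar} is semialgebraic in the jet of the symbol. By Tarski's theorem, an algorithm therefore decides whether a scalar differential operator on $\RR^n$ with polynomial coefficients over $\ZZ[i]$ satisfies \eqref{eq:melin}. One may hope to replace the operator inequalities of Theorem \ref{thm:main} by a similar algebraic condition. This is impossible.

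\begin{thm}\label{thm:undec}
There are integers $n,N$ and formally self-adjoint $N\times N$ second order differential operators $P_\ell$ on $\RR^n$, $\ell\in\NN$, with the following properties. Their principal symbols are non-negative, their coefficients are polynomials over $\ZZ[i]$ in $\ell$ and the coordinates, and no algorithm decides from $\ell$ whether $P_\ell$ satisfies Melin's inequality.
\end{thm}

Each $P_\ell$ is either non-negative or violates \eqref{eq:melin}. The same conclusion therefore holds for the Fefferman--Phong bound $(P_\ell u,u)\ge-C\|u\|^2$.

\subsection{Gap edges at rational flux}
On $\ell^2(\ZZ^2;\CC^N)$ consider the Harper-like operator with flux $\alpha$,
\begin{equation}\label{eq:harper}
H(\alpha)=\sum_{k\in\ZZ^2}t(k)\otimes W_\alpha(k),\qquad (W_\alpha(k)\psi)(j)=e^{i\alpha\,k\wedge j/2}\psi(j-k),
\end{equation}
where the matrices $t(k)=t(-k)^*$ decay exponentially. The edges of the spectral gaps of such operators are Lipschitz functions of $\alpha$, as shown by Bellissard \cite{Be}; see also \cite{CP,Ne}. At rational flux their one-sided derivatives are given by the Wilkinson--Rammal formula, under non-degeneracy hypotheses on the extrema of the band functions \cite{HS,RB}. Theorem \ref{thm:semi} requires no such hypotheses, so bands may cross at the edge, attain it along curves, or be flat.

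\begin{corr}\label{cor:edges}
Let $\alpha_0\in2\pi\mathbb Q$. Every gap of $\Spec H(\alpha_0)$, bounded or not, persists for $\alpha$ near $\alpha_0$. For each of its finite endpoints $\mathcal E(\alpha)$ there are $c_\pm\in\RR$ and $\delta>0$ such that
\[
\mathcal E(\alpha_0\pm h)=\mathcal E(\alpha_0)+c_\pm h+\mathcal O(h^{1+\delta}),\qquad h\to0^+.
\]
\end{corr}

The constants $c_\pm$ are expressed through Melin values by \eqref{eq:distance}.

\subsection*{Outline of the article}
Section \ref{sec:pdo} fixes notation and reduces lower bounds to finite matrices. In Section \ref{sec:wells} we compactify this family of matrices and prove Theorems \ref{thm:main} and \ref{thm:semi}. Theorem \ref{thm:undec} is proved in Section \ref{sec:undec}, and Corollary \ref{cor:edges} in Section \ref{sec:harper}. Appendix \ref{sec:aux} contains the proof of the localization formula. The examples in Appendix \ref{sec:examples} justify Remark 2 and show that Theorem \ref{thm:main}(iii) holds neither for smooth symbols nor with a uniform $\delta$.

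\section{Semiclassical Weyl operators}\label{sec:pdo}

\subsection*{Notation}
Let $C_b^\infty$ be the space of smooth $N\times N$ matrix functions on $\RR^{2n}$ that are bounded with all derivatives. We write $a^w=a^w(y,D_y)$ and $\Op_h(a)=a^w(x,hD)$, $0<h\le1$, and refer to \cite{H85,Zw} for the calculus. We use the Calder\'on--Vaillancourt bound $\|a^w\|\le C\max_{|\alpha|\le M}\|\partial^\alpha a\|_\infty$, where $M=M(n)$. We also use the sharp G\aa rding inequality for systems \cite[Theorem 18.6.14]{H85}: if $0\le A\in C_b^\infty$, then $\Op_h(A)\ge-Ch$.

For $X=(x,\xi)$, the unitary map $U_{X,h}v(x')=h^{-n/4}e^{ix'\cdot\xi/h}v((x'-x)/\sqrt h)$ satisfies
\begin{equation}\label{eq:rescale}
U_{X,h}^*\Op_h(a)U_{X,h}=a(X+\sqrt h\,\cdot)^w.
\end{equation}
Let $a_j=(y_j+\partial_{y_j})/\sqrt2$ and $\mathcal N=\sum_ja_j^*a_j$. For an integer $K\ge1$, let $\mathcal H_K\subset\mathscr S(\RR^n;\CC^N)$ be spanned by the eigenfunctions of $\mathcal N$ with eigenvalue at most $K$. These finite-dimensional spaces are invariant under constant matrices, and their union is dense in $\mathscr S$. For the coordinate functions $Y_1,\dots,Y_{2n}$ we have
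\begin{equation}\label{eq:ladder}
\|Y_{j_1}^w\cdots Y_{j_k}^wu\|\le C_kK^{k/2}\|u\|,\qquad u\in\mathcal H_K.
\end{equation}

\subsection{Localization in phase space}
The following form of the IMS formula cuts a function into pieces that lie in $\mathcal H_K$. It is proved in Appendix \ref{sec:aux}.

\begin{lemm}[IMS]\label{lem:IMS}
For every $K\ge1$ and $u\in L^2(\RR^n;\CC^N)$ there is a continuous family $u_Z\in\mathcal H_K$, $Z\in\RR^{2n}$, such that $\int\|u_Z\|^2\,dZ=\|u\|^2$ and
\[
\Big|(a^wu,u)-\int(a(Z+\cdot)^wu_Z,u_Z)\,dZ\Big|\le\frac CK\max_{2\le|\alpha|\le M+2}\|\partial^\alpha a\|_\infty\,\|u\|^2
\]
for all $a\in C_b^\infty$. The constant $C$ depends only on $n$ and $N$.
\end{lemm}

Let $A,B\in C_b^\infty$ be Hermitian, with $A\ge0$. Put $Q_X(Y)=\frac12A''(X)(Y,Y)$ and
\begin{align*}
t_{X,h}(Y)&=h^{-1}A(X)+h^{-1/2}A'(X)Y+Q_X(Y),\\
\lambda_K(X,h)&=\min\big\{((t_{X,h}^w+B(X))u,u):\ u\in\mathcal H_K,\ \|u\|=1\big\}.
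\end{align*}
The next statement is a version of H\"ormander's reduction to Taylor polynomials \cite{H79}.

\begin{prop}\label{prop:taylor}
There are constants $C_A$, depending only on $A$, and $C$, depending on $A$ and $B$, such that
\[
-C_AK^{-1}-Ch^{1/2}K^{3/2}\le\frac{E(h)}h-\inf_X\lambda_K(X,h)\le Ch^{1/2}K^{3/2}.
\]
\end{prop}

\begin{proof}
By Taylor's formula,
\[
(h^{-1}A+B)(X+\sqrt hY)-t_{X,h}(Y)-B(X)=\sqrt h\sum_{|\alpha|\le3}Y^\alpha r_\alpha(Y),
\]
with $r_\alpha$ bounded in $C_b^\infty$ uniformly in $X$ and $h$. For any symbol $c$, the symbol of $(Y_jc)^w-c^wY_j^w$ is a constant times a first derivative of $c$. Hence $(Y^\alpha r_\alpha)^w$ is a finite sum of terms $c^wY_{j_1}^w\cdots Y_{j_k}^w$ with $k\le3$ and $c$ bounded in $C_b^\infty$. By \eqref{eq:ladder}, for $u\in\mathcal H_K$,
\begin{equation}\label{eq:taylor}
\big\|(h^{-1}A+B)(X+\sqrt h\,\cdot)^wu-(t_{X,h}^w+B(X))u\big\|\le Ch^{1/2}K^{3/2}\|u\|.
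\end{equation}
Together with \eqref{eq:rescale} this gives the upper bound.

For the lower bound, apply Lemma \ref{lem:IMS} to $a(Y)=(h^{-1}A+B)(\sqrt hY)$, for which $\inf\Spec a^w=E(h)/h$. The derivatives of $a$ of orders $2,\dots,M+2$ are bounded by a constant depending only on $A$, plus $\mathcal O(h)$. It remains to use \eqref{eq:taylor} with $X=\sqrt hZ$ under the integral.
\end{proof}

If $K\le h^{-1/5}$ then $h^{1/2}K^{3/2}\le K^{-1}$. The proposition and the sharp G\aa rding inequality therefore give
\begin{equation}\label{eq:twosided}
\Big|\frac{E(h)}h-\inf_X\lambda_K(X,h)\Big|\le\frac CK,\qquad\inf_X\lambda_K(X,h)\ge-C_1,\qquad1\le K\le h^{-1/5}.
\end{equation}

\section{Lower bounds near degenerate wells}\label{sec:wells}

Until \S\ref{ss:hom}, $A,B\in C_b^\infty$ are Hermitian, $A\ge0$, and $\mu$ is the Melin value of $(A,B)$.

\subsection{Normal form}
The coefficients of $t_{X,h}$ are unbounded as $h\to0$. A congruence by a constant matrix removes this difficulty.

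\begin{lemm}\label{lem:normal}
Let $S=(1+A(X)/h)^{-1/2}$. There is a unique Hermitian matrix-valued linear form $G$ such that $SG(Y)+G(Y)S=h^{-1/2}S(A'(X)Y)S$. It satisfies $\|G(Y)\|\le C_2|Y|$ with $C_2$ independent of $X$ and $h$, and
\begin{equation}\label{eq:normal}
S\,t_{X,h}(Y)\,S=1-S^2+SG(Y)+G(Y)S+SQ_X(Y)S.
\end{equation}
\end{lemm}

\begin{proof}
For $w\in\CC^N$, the function $\langle A(\cdot)w,w\rangle$ is non-negative and its second derivatives are $\mathcal O(|w|^2)$. Glaeser's inequality $|f'|^2\le2f\sup\|f''\|$ gives
\[
|\langle(A'(X)Y)w,w\rangle|\le C|Y|\,|w|\,\langle A(X)w,w\rangle^{1/2}.
\]
Let $w_1,\dots,w_N$ be an orthonormal eigenbasis of $A(X)$, with eigenvalues $\alpha_j$. Taking $w=w_j+i^lw_k$, $l=0,\dots,3$, and polarizing, we obtain
\[
|\langle(A'(X)Y)w_j,w_k\rangle|\le C|Y|(\sqrt{\alpha_j}+\sqrt{\alpha_k}).
\]
The eigenvalues $s_j=(1+\alpha_j/h)^{-1/2}$ of $S$ satisfy $s_j\sqrt{\alpha_j/h}\le1$. In this basis the $(j,k)$ entry of $h^{-1/2}S(A'(X)Y)S$ is therefore at most $C|Y|(s_j+s_k)$ in modulus. The corresponding entry of $G(Y)$ is obtained by dividing by $s_j+s_k$. Finally, $h^{-1}SA(X)S=1-S^2$.
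\end{proof}

We write $\gamma(X,h)=(X,S,G)$ for the triple in the lemma. More generally, a \emph{triple} is any $\gamma=(X,S,G)$ with $X\in\RR^{2n}$, $0\le S\le1$, and $G$ a Hermitian linear form with $\|G(Y)\|\le C_2|Y|$. We let $q_\gamma$ be the right-hand side of \eqref{eq:normal}. A \emph{limit triple over $\rho$} is a limit of $\gamma(X_j,h_j)$ with $X_j\to\rho$ and $h_j\to0$.

The function under the limit in \eqref{eq:tangent} differs from $q_{\gamma(X_j,h_j)}$ by $\mathcal O(h_j^{1/2}|Y|^3)$, and the triples $\gamma(X_j,h_j)$ are bounded. Hence
\[
\mathcal L_\rho=\{q_\gamma:\ \gamma\text{ is a limit triple over }\rho\},
\]
and $S_{q_\gamma}=S$. This proves the assertions made after Definition \ref{def:tangent}.

Let $\Gamma\subset\RR^{2n}$ be a finite union of closed balls. Put $\mathcal G_h=\{\gamma(X,h):X\in\Gamma\}$, and let $\mathcal G_0$ be the compact set of all limits of sequences $\gamma_j\in\mathcal G_{h_j}$ with $h_j\to0$.

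\begin{lemm}\label{lem:hausdorff}
The quantity $d_+(h)=\sup_{\gamma\in\mathcal G_h}\dist(\gamma,\mathcal G_0)$ tends to $0$ with $h$. If $A$ is real analytic near $\Gamma$, the Hausdorff distance $d(h)$ between $\mathcal G_h$ and $\mathcal G_0$ is $\mathcal O(h^\theta)$ for some $\theta>0$.
\end{lemm}

\begin{proof}
The first assertion follows by compactness. For the second we use the structure $\RR_{\rm an}$ of globally subanalytic sets. A function $(0,1)\to\RR$ definable in this structure either vanishes near $0$, or is asymptotic to $ch^r$ with $c\ne0$ and $r\in\mathbb Q$, see \cite{vdD}.

The family $(\mathcal G_h)_{0<h<1}$ is definable, since it is given by $X\in\Gamma$, $S\ge0$, $S^2(h+A(X))=h$ and the equation for $G$. Hence $\mathcal G_0$ and $d$ are definable. For $\gamma\in\mathcal G_0$, the definable function $h\mapsto\dist(\gamma,\mathcal G_h)$ has lower limit $0$, so it tends to $0$. These functions are $1$-Lipschitz in $\gamma$, so the convergence is uniform on $\mathcal G_0$. Thus $d(h)\to0$, and therefore $d(h)=\mathcal O(h^\theta)$.
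\end{proof}

\subsection{Stability of the local models}
For a triple $\gamma=(X,S,G)$ define
\begin{align*}
\mathcal F_{\gamma,\lambda}(u)&=\big((q_\gamma^w+S(B(X)-\lambda)S)u,u\big),\\
\lambda_K(\gamma)&=\sup\{\lambda\in\RR:\ \mathcal F_{\gamma,\lambda}\ge0\text{ on }\mathcal H_K\}.
\end{align*}
For real $\lambda$, we have $\lambda_K(\gamma)\ge\lambda$ if and only if $\mathcal F_{\gamma,\lambda}\ge0$ on $\mathcal H_K$, and this condition is closed in $\gamma$. When $h>0$ the matrix $S$ is invertible, so \eqref{eq:normal} gives $\lambda_K(\gamma(X,h))=\lambda_K(X,h)$. The numbers $\lambda_K(\gamma)$ decrease with $K$, and by the density of $\bigcup_K\mathcal H_K$,
\begin{equation}\label{eq:mu}
\mu(\rho)=\inf\{\lambda_K(\gamma):\ K\ge1,\ \gamma\text{ a limit triple over }\rho\}.
\end{equation}
The upper bound in Proposition \ref{prop:taylor}, with $K$ fixed and $h\to0$, now shows that
\begin{equation}\label{eq:necessary}
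\mu(\rho)\ge\liminf_{h\to0^+}E(h)/h\qquad\text{for all }\rho.
\end{equation}

For the converse we must transfer lower bounds from a limit triple to nearby triples. The difficulty is that a change of $\gamma$ produces an error proportional to $\|u\|^2$, whereas a change of $\lambda$ only controls $\|Su\|^2$.

\begin{lemm}\label{lem:stable}
For every $R>0$ there is a $C$ such that, for all triples $\gamma,\gamma'$, all $K\ge1$ and $|\lambda|\le R$,
\[
\lambda_K(\gamma')\ge\lambda\quad\Longrightarrow\quad\lambda_K(\gamma)\ge\lambda-CK^2|\gamma-\gamma'|.
\]
\end{lemm}

\begin{proof}
Let $\gamma=(X,S,G)$ and $u\in\mathcal H_K$. By \eqref{eq:normal} and \eqref{eq:ladder},
\begin{align*}
\mathcal F_{\gamma,\lambda}(u)&=\|u\|^2+2\operatorname{Re}(G^wu,Su)+\big((Q_X^w+B(X)-\lambda-1)Su,Su\big)\\
&\ge\|u\|^2-CK^{1/2}\|u\|\,\|Su\|-CK\|Su\|^2.
\end{align*}
Consequently
\begin{equation}\label{eq:coercive}
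\|u\|^2\le2\mathcal F_{\gamma,\lambda}(u)+C'K\|Su\|^2.
\end{equation}
The coefficients of the polynomial $q_\gamma+S(B(X)-\lambda)S$ are uniformly Lipschitz in $\gamma$. Since $\mathcal F_{\gamma',\lambda}(u)\ge0$, we get $\mathcal F_{\gamma,\lambda}(u)\ge-\eps\|u\|^2$ with $\eps=C''K|\gamma-\gamma'|$. Inserting \eqref{eq:coercive} gives
\[
(1+2\eps)\mathcal F_{\gamma,\lambda}(u)\ge-C'K\eps\|Su\|^2.
\]
Hence $\mathcal F_{\gamma,\lambda-C'K\eps}(u)\ge0$.
\end{proof}

\subsection{The bottom of the spectrum}

\begin{proof}[Proof of Theorem \ref{thm:semi}]
Let $\Gamma$ be a closed ball so large that $A\ge c$ outside its interior, or, in the periodic case, that its interior contains a closed period cell. Put
\[
e_K(h)=\inf_{\gamma\in\mathcal G_h}\lambda_K(\gamma),\qquad h\ge0.
\]
By \eqref{eq:mu}, $e_K(0)$ decreases to $\mu_*$ as $K\to\infty$.

Let $h>0$ be small and $K\le h^{-1/5}$. Choose $X\in\Gamma$ with $\det A(X)=0$, and let $u$ be the ground state of $\mathcal N$ times a vector in $\ker A(X)$. The first two terms of $t_{X,h}$ do not contribute to $(t_{X,h}^wu,u)$, so $e_K(h)\le C$. In the non-periodic case, $X\notin\Gamma$ implies
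\[
\lambda_K(X,h)\ge c/h-C(K/h)^{1/2}-CK\ge c/(2h).
\]
In both cases, then, $\inf_X\lambda_K(X,h)=e_K(h)$. By \eqref{eq:twosided} there is an $R$ such that
\begin{equation}\label{eq:eK}
|E(h)/h-e_K(h)|\le C/K,\qquad|e_K(h)|\le R-1.
\end{equation}

Fix $K$. Since the condition $\lambda_K(\gamma)\ge\lambda$ is closed, $e_K(0)\ge\liminf_{h\to0}e_K(h)\ge-R$. Lemma \ref{lem:stable} gives
\[
e_K(h)\ge\min(e_K(0),R)-CK^2d_+(h).
\]
As $d_+(h)\to0$ and $e_K(h)\le R-1$, we conclude that $e_K(0)=\liminf_{h\to0}e_K(h)$. By \eqref{eq:eK}, this number differs from $\liminf E(h)/h$ by at most $C/K$. Letting $K\to\infty$ proves the first assertion, and shows that $|e_K(0)-\mu_*|\le C/K$.

If $A$ is analytic, Lemma \ref{lem:stable}, used in both directions, gives $|e_K(h)-e_K(0)|\le CK^2d(h)$. By Lemma \ref{lem:hausdorff},
\[
|E(h)/h-\mu_*|\le C(K^{-1}+K^2h^\theta).
\]
Take $K=\lfloor h^{-\delta}\rfloor$ with $\delta=\min(1/5,\theta/3)$.
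\end{proof}

We also need a lower bound when $\mu$ is controlled only on a compact set. For this we add a scalar mass term to the subprincipal symbol.

\begin{prop}\label{prop:local}
Let $\Gamma$ be a finite union of closed balls on which $\mu\ge\lambda$, where $\lambda\in\RR$. Let $\omega\in C_0^\infty(\RR^{2n};[0,1])$ be supported in $\Gamma$. Then there are a constant $C_0$ and a bounded function $r(h)\ge0$, tending to $0$ with $h$, such that
\[
\Op_h\big(A+hB+C_0h(1-\omega)\big)\ge h(\lambda-r(h)).
\]
If $A$ is real analytic near $\Gamma$, then $r(h)=\mathcal O(h^\delta)$ for some $\delta\in(0,1/5]$.
\end{prop}

\begin{proof}
It suffices to consider small $h$. Take $K=\lfloor\min(h^{-1/5},d_+(h)^{-1/3})\rfloor$. By \eqref{eq:mu} we have $\lambda_K\ge\lambda$ on $\mathcal G_0$, so Lemma \ref{lem:stable} gives $\lambda_K(X,h)\ge\lambda-C/K$ for $X\in\Gamma$. With $C_1$ from \eqref{eq:twosided} and $C_0=C_1+|\lambda|$, it follows that
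\[
\lambda_K(X,h)+C_0(1-\omega(X))\ge\lambda-C/K\qquad\text{for all }X\in\RR^{2n}.
\]
The left-hand side is the function $\lambda_K(X,h)$ of the pair $(A,B+C_0(1-\omega))$. Applying \eqref{eq:twosided} to this pair gives the estimate with $r(h)=C/K$, and Lemma \ref{lem:hausdorff} gives the bounds on $r$.
\end{proof}

\begin{lemm}\label{lem:lsc}
The Melin value is lower semicontinuous.
\end{lemm}

\begin{proof}
Let $\lambda<\mu(\rho)$ and fix $K$. For $X$ in some neighborhood $V$ of $\rho$ and all small $h$, we have $\lambda_K(X,h)\ge\lambda-1/K$. Indeed, otherwise a sequence of triples violating this bound would converge to a limit triple over $\rho$, contradicting Lemma \ref{lem:stable}.

Choose $\omega\in C_0^\infty(V;[0,1])$ equal to $1$ near $\rho$, and $C_0$ as in the preceding proof. Let $\widetilde E(h)$ be the quantity \eqref{eq:E} for the pair $(A,B+C_0(1-\omega))$. Proposition \ref{prop:taylor} gives $\liminf\widetilde E(h)/h\ge\lambda-(1+C_A)/K$. By \eqref{eq:necessary}, the same lower bound holds for $\mu$ wherever $\omega=1$. Since $C_A$ does not depend on $\omega$ or $K$, the lemma follows.
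\end{proof}

\subsection{Homogeneous symbols}\label{ss:hom}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: Necessity.} Fix $\rho=(x_0,\xi_0)$. Let $\chi\in C_0^\infty(T^*\Omega\setminus0)$ be non-negative and equal to $1$ near $\rho$, and let $\phi\in C_0^\infty(\Omega)$ equal $1$ near $x_0$. Put $A=\chi p_m$ and $B=\chi p_{m-1}$. Suppose that $X_j\to\rho$, $h_j\to0$ and $v_j\to v_\infty$ in $\mathcal H_K$. The functions $u_j=\phi U_{X_j,h_j}v_j$ are semiclassically microlocalized at $\rho$, so
\begin{equation}\label{eq:packets}
\begin{split}
h_j^m(Pu_j,u_j)&=\big((A+h_jB)(X_j+h_j^{1/2}\,\cdot)^wv_j,v_j\big)+\mathcal O(h_j^2),\\
h_j^{2s}\|u_j\|_s^2&\to|\xi_0|^{2s}\|v_\infty\|^2,\qquad s\in\RR.
\end{split}
\end{equation}
Multiplying \eqref{eq:melin} by $h_j^m$ and passing to the limit shows that $p_m(\rho)\ge0$.

Now let $(X_j,h_j)$ define $q\in\mathcal L_\rho$, and take $v_j=S_jv$ with $v\in\mathcal H_K$. By \eqref{eq:packets}, \eqref{eq:taylor} and \eqref{eq:normal},
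\[
h_j^{m-1}(Pu_j,u_j)\to\big((q^w+S_qp_{m-1}(\rho)S_q)v,v\big).
\]
Under \eqref{eq:melin} this limit is at least $-\eps|\xi_0|^{m-1}\|S_qv\|^2$ for every $\eps>0$, so $\mu(\rho)\ge0$. Under \eqref{eq:strict} we obtain $\mu(\rho)\ge c|\xi_0|^{m-1}$ in the same way.

\emph{Step 2: Dyadic decomposition.} Assume now that $p_m\ge0$ and $\mu\ge0$, and let $u\in C_0^\infty(\Omega_0;\CC^N)$. Choose $\phi_1,\phi_2\in C_0^\infty(\Omega;[0,1])$ with $\phi_1=1$ near $\Omega_0$ and $\phi_2=1$ near $\supp\phi_1$. Choose finitely many real $\psi_l\in C_0^\infty(\RR^n)$, each supported in a closed ball $V_l\not\ni0$, such that $\sum_l\sum_{k\ge0}\psi_l(2^{-k}\xi)^2=1$ for large $|\xi|$. Let $p$ be the symbol $\phi_2(x)(p_m+p_{m-1})$, cut off in a neighborhood of $\xi=0$ that meets none of the sets $2^kV_l$.

Regard $(\psi_l(2^{-k}\xi))_{k,l}$ as an $\ell^2$-valued symbol of order zero. Its components are real and scalar, so the first order terms in the composition formula cancel, and $\sum_{k,l}\psi_l(2^{-k}D)p^w\psi_l(2^{-k}D)-p^w$ has order $m-2$. The operator $P-p^w$ also has order $m-2$ near $\Omega_0$. With $u_{kl}=\psi_l(2^{-k}D)u$ we get
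\begin{equation}\label{eq:dyadic}
(Pu,u)=\sum_{k,l}(p^wu_{kl},u_{kl})+\mathcal O(\|u\|_{(m-2)/2}^2).
\end{equation}

\emph{Step 3: Sufficiency.} Choose $\chi_1,\chi_2\in C_0^\infty(\RR^n\setminus0;[0,1])$ with $\chi_1=1$ on $\bigcup V_l$ and $\chi_2=1$ near $\supp\chi_1$. Put
\[
A=\phi_2(x)\chi_2(\xi)p_m,\qquad B=\phi_2(x)\chi_2(\xi)p_{m-1},\qquad\omega=\phi_1(x)\chi_1(\xi).
\]
Let $\Gamma\supset\supp\omega$ be a finite union of closed balls in the interior of $\{\phi_2\chi_2=1\}$. On the Fourier side, the kernel of a Weyl operator at $(\xi,\xi')$ involves the symbol only at the frequency $(\xi+\xi')/2$. Since $V_l$ is convex, for $h=2^{-k}$ we have
\begin{align*}
(p^wu_{kl},u_{kl})&=h^{-m}(\Op_h(A+hB)u_{kl},u_{kl}),\\
(\Op_h(1-\omega)u_{kl},u_{kl})&=((1-\phi_1)u_{kl},u_{kl})=\mathcal O(h^\infty)\|u\|_{(m-2)/2}^2.
\end{align*}
The last estimate holds because $\supp(1-\phi_1)$ is at positive distance from $\Omega_0$. If $\mu\ge\lambda$ on $\Gamma$, then Proposition \ref{prop:local} and \eqref{eq:dyadic} give
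\[
(Pu,u)\ge\sum_{k,l}\big(\lambda-r(2^{-k})\big)2^{k(m-1)}\|u_{kl}\|^2-C\|u\|_{(m-2)/2}^2.
\]
For $s\ge(m-2)/2$, the expression $\sum_{k,l}2^{2ks}\|u_{kl}\|^2+\|u\|^2_{(m-2)/2}$ is equivalent to $\|u\|_s^2$. Also $r(h)\le\eps+C_\eps h$ for every $\eps>0$. Taking $\lambda=0$ proves (i). If $\mu>0$ everywhere, Lemma \ref{lem:lsc} allows us to take $\lambda>0$, which proves (ii). If $p_m$ is analytic then $r(h)=\mathcal O(h^\delta)$, which proves (iii).
\end{proof}

\section{Oscillators and Diophantine equations}\label{sec:undec}

By Matiyasevich's theorem \cite{Ma}, there is a polynomial $f\in\ZZ[\ell,z_1,\dots,z_d]$ such that no algorithm decides, given $\ell\in\NN$, whether $f(\ell,\cdot)$ has a zero in positive integers. Substituting number operators into a Diophantine polynomial is a known device, see Kieu \cite{Ki}. It produces an operator of high order. Our task is to simulate that operator by a system whose leading symbol is a non-negative quadratic form.

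Write $f=\sum_{0\le\alpha\le\nu}c_\alpha(\ell)z^\alpha$, where $\nu\ne0$ is a fixed multi-index. Let $\mathcal T$ consist of the points of a monotone lattice path from $0$ to $\nu$, together with all $\nu+\alpha$, $0\le\alpha\le\nu$. To each $\beta\in\mathcal T\setminus\{0\}$ assign a parent $\beta'=\beta-\mathbf e_{j(\beta)}\in\mathcal T$, in such a way that the chain of parents starting at any $\nu+\alpha$ passes through $\nu$.

We work on $\RR^{1+d}$, with annihilation operators $a_0,\dots,a_d$. Let $N=2|\mathcal T|-1$, and denote the components of $U\in\mathscr S(\RR^{1+d};\CC^N)$ by $u_\beta$ ($\beta\in\mathcal T$) and $w_\beta$ ($\beta\in\mathcal T\setminus\{0\}$). Define $N$ residuals by
\[
\mathcal R_\beta=a_0w_\beta-a_{j(\beta)}^*u_{\beta'},\qquad\mathcal R'_\beta=a_0^*u_\beta-a_{j(\beta)}w_\beta,\qquad\mathcal R_*=a_0^*\sum_\alpha c_\alpha u_{\nu+\alpha},
\]
and put
\begin{equation}\label{eq:form}
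F_\ell(U)=N\Big(2+\sum_\alpha c_\alpha^2\Big)^2\sum_{\mathcal R}\|\mathcal R\|^2+\|a_0u_0\|^2-\|u_0\|^2,
\end{equation}
where $\mathcal R$ runs over the residuals.

\begin{lemm}\label{lem:dioph}
The form $F_\ell$ is non-negative if and only if $f(\ell,\cdot)$ has no zero in positive integers.
\end{lemm}

\begin{proof}
The commuting operators $M_j=a_ja_j^*$, $1\le j\le d$, are diagonal in the Hermite basis of $L^2(\RR^d)$, with joint spectrum $\{1,2,\dots\}^d$. Let $\varphi_0,\varphi_1$ be the first two Hermite functions in the zeroth variable.

Suppose $f(\ell,z)=0$, and choose $v\ne0$ with $M_jv=z_jv$. For
\[
u_\beta=z^\beta\varphi_0\otimes v,\qquad w_\beta=z^{\beta'}\varphi_1\otimes a_{j(\beta)}^*v
\]
all residuals vanish and $a_0u_0=0$. Thus $F_\ell(U)=-\|v\|^2<0$.

Suppose now that there is no zero. Let $U$ be arbitrary and put $R=\sum_{\mathcal R}\|\mathcal R\|$. Expand in Hermite functions of the zeroth variable. Let $v_\beta$ and $r_\beta$ be the coefficients of $\varphi_0$ in $u_\beta$ and $\mathcal R_\beta$, and let $r'_\beta$ be the coefficient of $\varphi_1$ in $\mathcal R_\beta'$. With $j=j(\beta)$,
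\[
\eps_\beta:=v_\beta-M_jv_{\beta'}=r_\beta'+a_jr_\beta.
\]
Since $\|M_j^{-1}\|\le1$ and $\|M_j^{-1}a_j\|\le1$, we have $\|M_j^{-1}\eps_\beta\|\le\|\mathcal R_\beta\|+\|\mathcal R'_\beta\|$. Moreover,
\begin{equation}\label{eq:telescope}
M^{-\beta}v_\beta-M^{-\beta'}v_{\beta'}=M^{-\beta}\eps_\beta.
\end{equation}
Put $g=M^{-\nu}v_\nu$. Summing \eqref{eq:telescope} along the path from $0$ to $\nu$ gives $\|g-v_0\|\le R$. Summing along the chain from $\nu$ to $\nu+\alpha$ and applying $M^\alpha$ gives
\[
\|M^{-\nu}v_{\nu+\alpha}-M^\alpha g\|\le\sum_\beta\|M^{\alpha-\beta}\eps_\beta\|\le R,
\]
because $\beta\ge\nu+\mathbf e_{j(\beta)}\ge\alpha+\mathbf e_{j(\beta)}$ for every term. The coefficient of $\varphi_1$ in $\mathcal R_*$ is $\sum c_\alpha v_{\nu+\alpha}$, so
\[
\|f(\ell,M)g\|\le\Big(1+\sum|c_\alpha|\Big)R.
\]
The eigenvalues of $f(\ell,M)$ are non-zero integers, so $\|g\|\le\|f(\ell,M)g\|$. As the $c_\alpha$ are integers, it follows that $\|v_0\|\le(2+\sum c_\alpha^2)R$. Finally, $R^2\le N\sum\|\mathcal R\|^2$ and $\|u_0\|^2\le\|v_0\|^2+\|a_0u_0\|^2$. Hence $F_\ell(U)\ge0$.
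\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:undec}]
Let $n=d+2$, with coordinates $(x_0,\dots,x_d,y)$, and put $Z_j=x_jD_y+iD_{x_j}$. In \eqref{eq:form}, replace $a_j$ by $Z_j$, $a_j^*$ by $Z_j^*$, and the last term by $-2(D_yu_0,u_0)$. The result is the quadratic form of a formally self-adjoint second order system $P_\ell$, with coefficients of the required kind. Its principal symbol is non-negative, since all terms of the form but the last are squares.

Take the Fourier transform in $y$, with dual variable $\eta$. For $\eta\le0$ every term is non-negative. For $\eta>0$, a dilation by $\sqrt\eta$ turns $Z_j$ into $\sqrt{2\eta}\,a_j$, and the form into $2\eta F_\ell$. Thus $P_\ell\ge0$ if $F_\ell\ge0$.

If instead $F_\ell(U)<0$, let $\chi\in C_0^\infty(\RR^n)$ with $\chi(0)=1$, and put
\[
u_\eta=\chi(x,y)e^{i\eta y}\eta^{(d+1)/4}U(\sqrt\eta\,x).
\]
As $\eta\to+\infty$ we have $\eta^{-1}(P_\ell u_\eta,u_\eta)\to2F_\ell(U)\|\chi(0,\cdot)\|^2<0$, while $\|u_\eta\|_{1/2}^2=\mathcal O(\eta)$ and $\|u_\eta\|=\mathcal O(1)$. So \eqref{eq:melin} fails. The theorem now follows from Lemma \ref{lem:dioph} and the choice of $f$.
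\end{proof}

\section{Wells in magnetic lattice models}\label{sec:harper}

We first recall the semiclassical representation of \eqref{eq:harper} near a rational flux \cite{HS,RB}. The magnetic translations satisfy
\begin{equation}\label{eq:cocycle}
W_\alpha(k)W_\alpha(k')=e^{i\alpha\,k\wedge k'/2}W_\alpha(k+k').
\end{equation}
For $\alpha_0\in2\pi\mathbb Q$ there are finite unitary matrices with $J_1J_2=e^{i\alpha_0}J_2J_1$. Put
\[
w_k^\pm(x,\xi)=e^{-i\alpha_0k_1k_2/2}J_1^{k_1}J_2^{k_2}\,e^{i(k_1\xi\pm k_2x)},\qquad\mathcal M_\pm=\sum_kt(k)\otimes w_k^\pm.
\]
The symbol $\mathcal M_\pm$ is Hermitian, periodic and real analytic. The functions $w_k^\pm$ satisfy \eqref{eq:cocycle} with $\alpha=\alpha_0$, and the operators $\Op_h(w_k^\pm)$ satisfy it with $\alpha=\alpha_0\pm h$.

For each of these three families and each $\vartheta\in\RR^2$, multiplication of the $k$th element by $e^{i\vartheta\cdot k}$ is induced by a translation or a gauge transformation. Averaging over $\vartheta$ gives the canonical trace of the rotation algebra, which is faithful. Each family therefore generates a faithful copy of that algebra, and
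\[
\Spec H(\alpha_0)=\bigcup_X\Spec\mathcal M_\pm(X),\qquad\Spec H(\alpha_0\pm h)=\Spec\Op_h(\mathcal M_\pm).
\]

\begin{proof}[Proof of Corollary \ref{cor:edges}]
Let $z\in\RR$ with $d_0=\dist(z,\Spec H(\alpha_0))>0$. By the composition formula,
\[
(\Op_h(\mathcal M_\pm)-z)^2-d_0^2=\Op_h(A+hB)+\mathcal O(h^2),
\]
where $A=(\mathcal M_\pm-z)^2-d_0^2$ and $B=\frac1{2i}[\partial_\xi\mathcal M_\pm,\partial_x\mathcal M_\pm]$. This pair satisfies the hypotheses of Theorem \ref{thm:semi}, with $A$ analytic. If $\mu_\pm$ denotes the infimum of its Melin value, then
\begin{equation}\label{eq:distance}
\dist(z,\Spec H(\alpha_0\pm h))=d_0+\frac{\mu_\pm}{2d_0}\,h+\mathcal O(h^{1+\delta}).
\end{equation}

For a bounded gap $(\mathcal E_1,\mathcal E_2)$, first let $z$ be the midpoint. Then \eqref{eq:distance} shows that $(\mathcal E_1+Ch,\mathcal E_2-Ch)$ contains no spectrum. Next let $z$ be a point of the gap that is closer to the endpoint under consideration. For small $h$, the nearest point of the spectrum must then lie on the side of that endpoint, and \eqref{eq:distance} is the required expansion. For the two unbounded gaps, take $|z|>\sum_k\|t(k)\|$.
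\end{proof}

\appendix

\section{Auxiliary results}\label{sec:aux}

We prove the localization formula by identifying the localized operator with an average of phase space translates. Averaging arguments of a similar kind are used for magnetic operators in \cite{CP}.

\begin{proof}[Proof of Lemma \ref{lem:IMS}]
For $Z=(z,\zeta)$ let $\sigma_Z(y,\eta)=\zeta\cdot y-z\cdot\eta$ and $T_Z=\exp(i\sigma_Z^w)$. Then
\[
T_Z^*a^wT_Z=a(Z+\cdot)^w,\qquad T_ZT_WT_Z^*=e^{-i\sigma_W(Z)}T_W.
\]
The scalar operator $F=c(K-\mathcal N)_+$ has an even Schwartz function as its Weyl symbol. Hence $F=\int g(W)T_W\,dW$ with $g\in\mathscr S$ even. Choose $c>0$ so that $\varrho=(2\pi)^{2n}|g|^2$ is a probability density, and put $u_Z=FT_Z^*u\in\mathcal H_K$. Then
\[
T_Zu_Z=\int e^{-i\sigma_W(Z)}g(W)T_Wu\,dW.
\]
Plancherel's theorem for $L^2$-valued functions gives
\[
\int(a(Z+\cdot)^wu_Z,u_Z)\,dZ=\int\varrho(W)(a^wT_Wu,T_Wu)\,dW=(\tilde a^wu,u),
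\]
where $\tilde a=\int\varrho(W)a(W+\cdot)\,dW$. The case $a=1$ is the first assertion. Since $\varrho$ is even, Taylor's formula gives
\[
\|\partial^\alpha(\tilde a-a)\|_\infty\le C\max_{|\beta|=2}\|\partial^{\alpha+\beta}a\|_\infty\int|W|^2\varrho(W)\,dW.
\]
By the Calder\'on--Vaillancourt bound, it remains to show that the last integral is $\mathcal O(1/K)$.

The Hilbert--Schmidt norm of $\int g(W)T_W\,dW$ on $L^2(\RR^n)$ is a fixed multiple of $\|g\|_{L^2}$, and $[Y_j^w,T_W]=W_jT_W$. Therefore
\[
\int|W|^2\varrho(W)\,dW=\frac{\sum_{j=1}^{2n}\|[Y_j^w,F]\|_{\rm HS}^2}{\|F\|_{\rm HS}^2}=\frac{2\sum_{j=1}^n\|[a_j,F]\|_{\rm HS}^2}{\|F\|_{\rm HS}^2}.
\]
Let $\Pi_t$ be the spectral projection of $\mathcal N$ onto $[0,t]$. Then $[a_j,F]=-c\,a_j\Pi_K$, so the last numerator is at most $2c^2K\operatorname{rank}\Pi_K$. The denominator is at least $c^2(K/2)^2\operatorname{rank}\Pi_{K/2}$. Since $\operatorname{rank}\Pi_t$ is comparable to $(1+t)^n$, the quotient is $\mathcal O(1/K)$.
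\end{proof}

\section{Systems with equal Taylor series}\label{sec:examples}

On $\Omega=\{(x,t,y)\in\RR^3:|t|<1\}$, with dual variables $(\xi,\tau,\eta)$, consider the differential operator $P=p_2^w-\frac38D_y$, where
\[
p_2=\tau^2+c(t)s(t)^2\eta^2+\begin{pmatrix}s(t)\eta&z\\\bar z&s(t)\eta\end{pmatrix}^2,\qquad z=\frac{x\eta+i\xi}{\sqrt2}.
\]
Here $0<c\le1$ is smooth, and either $s(t)=e^{-1/t^2}$, or $s(t)=t^k$ with $k\ge10$ even. The characteristic set is the symplectic manifold $\Sigma=\{x=t=\xi=\tau=0\}$. On $\Sigma$ the Hessian of $p_2$ is scalar and $\Tr^+Q_\rho=|\eta|/2$, so the condition of Theorem \ref{thm:scalar} holds strictly. When $s=e^{-1/t^2}$, the Taylor series of the symbol on $\Sigma$ does not depend on $c$.

\begin{prop}
If $c=1$ then $P\ge0$. If $c=1/2$ then \eqref{eq:melin} fails. If $c=1-t^2$ then \eqref{eq:melin} holds, but near the origin \eqref{eq:gain} fails for every $\delta>0$ when $s=e^{-1/t^2}$, and for every $\delta>1/k$ when $s=t^k$.
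\end{prop}

\begin{proof}
Take the Fourier transform in $y$, fix $t$ and $\eta\ne0$, and put $r=|\eta|s(t)^2$. Up to unitary equivalence, $p_2^w-D_t^2$ becomes $|\eta|$ times the Jaynes--Cummings operator
\[
a^*a+\tfrac12+(1+c)r+2\sqrt r\begin{pmatrix}0&a\\a^*&0\end{pmatrix}.
\]
Let $\varphi_j$ be the Hermite functions. The vector $(0,\varphi_0)$ has eigenvalue $(1+c)r+\frac12$. For $j\ge1$, the span of $(\varphi_{j-1},0)$ and $(0,\varphi_j)$ is invariant, with eigenvalues
\[
(1+c)r+j\pm\sqrt{4rj+1/4}.
\]
From $\sqrt w\le\frac{(1+c)w}{4j}+\frac j{1+c}$ we see that all eigenvalues are at least
\[
b(c)=\frac c{1+c}-\frac{1+c}{16}.
\]
The same bound for $c=0$ shows that they are also at least $cr-\frac1{16}$. Since $b(1)=\frac38$ and $D_t^2\ge0$, we get $P\ge0$ for $c=1$.

Let $c=1-t^2$ and $\eps>0$. The first bound is at least $\frac38-\eps$ for $t$ near $0$. On the remaining part of a compact subset of $(-1,1)$, the second bound exceeds $\frac38$ for large $|\eta|$. This proves \eqref{eq:melin}.

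For the negative statements, let $\Phi$ be the eigenfunction with $j=1$, $r=\frac3{16}$ and the minus sign. It does not depend on $c$, and its eigenvalue is $\frac3{16}(1+c)$. For large $\eta>0$ define $t_\eta>0$ by $\eta s(t_\eta)^2=\frac3{16}$. With $\chi\in C_0^\infty(\RR)$ equal to $1$ near $0$, let $u_\eta$ be the $L^2$-normalization of
\[
\chi(x)\chi(y)\chi\big(\eta^{1/4}(t-t_\eta)\big)e^{i\eta y}\Phi(\sqrt\eta\,x).
\]
On its support $\eta s(t)^2=\frac3{16}+\mathcal O(\eta^{-1/5})$ and $c(t)=c(t_\eta)+\mathcal O(\eta^{-1/4})$. The derivatives of the cutoffs contribute $\mathcal O(\eta^{1/2})$ to the quadratic form. Hence
\[
(Pu_\eta,u_\eta)=\tfrac3{16}\big(c(t_\eta)-1\big)\eta+\mathcal O(\eta^{4/5}),\qquad\|u_\eta\|_\sigma^2=\mathcal O(\eta^{2\sigma})\quad(\sigma\ge0).
\]
For $c=\frac12$ this contradicts \eqref{eq:melin}. For $c=1-t^2$ the main term is $-\frac3{16}t_\eta^2\eta$, and $t_\eta^2$ is comparable to $1/\log\eta$ or to $\eta^{-1/k}$, respectively. This gives the last assertion.
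\end{proof}

\end{document}
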